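\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[subsection]{Remark}
\newtheorem{question}[subsection]{Question}

\newcommand{\Pp}{\mathbb P}
\newcommand{\Qq}{\mathbb Q}
\newcommand{\Zz}{\mathbb Z}
\newcommand{\Cc}{\mathbb C}
\newcommand{\Bb}{\mathbb B}
\newcommand{\Oo}{\mathcal O}
\newcommand{\Qa}{\mathbb Q^{alg}}
\newcommand{\e}{\epsilon}
\newcommand{\lam}{\lambda}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\covol}{covol}

\title{Approximation by algebraic points: Philippon's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

We prove here that {\em every point of $\Pp^n(\Cc)$ can be approximated by an algebraic point, with given bounds on degree and height, to the precision conjectured by Philippon} \cite{ph}. The box principle gives a polynomial with a very small value at the point. The theorem says that only a constant in the exponent is lost when the polynomial is replaced by an algebraic point. This was proposed as a route to algebraic independence, and was known in low dimension; see \S\ref{earlier}.

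The idea we use is that of Ben Yaacov and Hrushovski \cite{byh}: a functional on divisors that is non-negative on the effective ones is a limit of heights of single algebraic points, with no need for convex combinations. They derive this over function fields from Legendre duality for the volume. Szachniewicz \cite{sz} carried it over to $\Qa$, and the case needed here also follows from a theorem of Balla\"y \cite{ba}.

The points obtained in this way have uncontrolled degree, so they cannot be the approximations we seek. We use them to test subvarieties. Intersection theory shows that a subvariety is close to the given point on average, and existential closure turns this average into a Galois orbit. A determinant formed from the orbit then shows that one conjugate, and hence the subvariety, is very close. The size of the determinant depends on the subvariety and not on the degree of the orbit.

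The theorem is stated in \S\ref{statement-s}, with a consequence for points of any transcendence degree. The facts on heights that we assume are listed in \S\ref{heights-s}.

In \S\ref{volume-s} we compare the number of small forms on a variety with arithmetic volumes, in a fixed degree.

\S\ref{proximity-s} introduces the average and the maximal proximity of a variety. Existential closure is used in \S\ref{orbits-s} to pass from the first to the second.

The proof is completed in \S\ref{descent-s}.

\medskip
\noindent{\bf Conventions.} We view $\Qa$ inside $\Cc$. A {\em variety} is an integral closed subscheme $Y$ of $\Pp^n_\Qq$, and $d(Y)$ is its degree. Thus a variety of dimension $0$ is a Galois orbit. The letters $c,C$ denote positive constants depending only on $n$, which may change from line to line; numbered constants stay fixed.

\section{The approximation property}\label{statement-s}

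Let $\|\cdot\|$ be the standard Hermitian norm on $\Cc^{n+1}$, and let
\[ \dist(x,y)=\frac{\|x\wedge y\|}{\|x\|\,\|y\|}. \]
For $\alpha\in\Pp^n(\Qa)$ let $d(\alpha)=[\Qq(\alpha):\Qq]$. Let $h(\alpha)\geq 0$ be the absolute logarithmic height, computed with $\|\cdot\|$ at the archimedean places.

\begin{thm}\label{main}
For each $n\geq1$ there are $c,C>0$ with the following property. For all $\theta\in\Pp^n(\Cc)$ and all reals $H\geq\Delta\geq C$, there exists $\alpha\in\Pp^n(\Qa)$ with
\[ d(\alpha)\leq\Delta^n,\qquad d(\alpha)h(\alpha)\leq H\Delta^{n-1}, \]
\[ \log\dist(\theta,\alpha)\leq-c\,d(\alpha)\bigl(H+\Delta h(\alpha)\bigr). \]
\end{thm}

We deduce at once the affine form of the conjecture, found in \cite[\S4]{wa}. For $\gamma\in(\Qa)^m$ write $d(\gamma)=[\Qq(\gamma):\Qq]$ and $\mu(\gamma)=d(\gamma)h(1:\gamma)$.

\begin{cor}\label{affine}
Let $\theta\in\Cc^m$ generate a field of transcendence degree $n\geq1$. There are $b,B>0$, depending on $\theta$, such that the following holds. Suppose
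\[ B\leq D_\nu\leq\mu_\nu,\quad D_\nu\leq D_{\nu+1}\leq2D_\nu,\quad \mu_\nu\leq\mu_{\nu+1}\leq2\mu_\nu,\quad \mu_\nu\to\infty. \]
Then for infinitely many $\nu$ there is $\gamma\in(\Qa)^m$ with
\[ d(\gamma)\leq D_\nu,\qquad \mu(\gamma)\leq\mu_\nu,\qquad \log\|\theta-\gamma\|\leq-b\,D_\nu^{1/n}\mu_\nu. \]
\end{cor}

\begin{proof}
Say $\theta_1,\ldots,\theta_n$ are algebraically independent. Each other $\theta_i$ is a simple root of a polynomial over $\Zz[\theta_1,\ldots,\theta_n]$. So for some $K=K(\theta)\geq1$, any algebraic $\alpha$ near enough to $\theta'=(1:\theta_1:\cdots:\theta_n)$ extends to a tuple $\gamma$ with
\[ \|\theta-\gamma\|\leq K\dist(\theta',\alpha),\quad d(\gamma)\leq Kd(\alpha),\quad \mu(\gamma)\leq Kd(\alpha)(1+h(\alpha)). \]
Put $\Delta_\nu=D_\nu^{1/n}$ and $H_\nu=\mu_\nu\Delta_\nu/D_\nu$. Then $H_\nu\geq\mu_\nu^{1/n}\geq\Delta_\nu$, and $H_\nu\to\infty$. If $B$ is large, Theorem~\ref{main} applies to $\theta'$ with $\Delta=\Delta_\nu/(2K)$ and $H=H_\nu/(2K)$. For large $\nu$ it gives $\gamma$ with $d(\gamma)\leq D_\nu$, $\mu(\gamma)\leq\mu_\nu$ and
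\[ \log\|\theta-\gamma\|\leq-2b\bigl(H_\nu d(\gamma)+\Delta_\nu\mu(\gamma)\bigr), \]
where $b=b(\theta)>0$.

Consider only the infinitely many $\nu$ with $H_\nu=\max_{i\leq\nu}H_i$. Let $i\leq\nu$ be least with $d(\gamma)\leq D_i$ and $\mu(\gamma)\leq\mu_i$. Since $\gamma\to\theta$ and $\theta$ is not algebraic, Northcott's theorem gives $i\to\infty$. By minimality, $d(\gamma)>D_i/2$ or $\mu(\gamma)>\mu_i/2$. In both cases $H_\nu d(\gamma)+\Delta_\nu\mu(\gamma)\geq\Delta_i\mu_i/2$, so the conclusion holds at the index $i$.
\end{proof}

Thus a lower bound for the distance from $\theta$ to algebraic points bounds the transcendence degree of $\theta$ from below. This was the motivation for the conjecture.

\subsection{Earlier work}\label{earlier}
For $n=1$, results of this kind go back to Wirsing \cite{wi}. Versions uniform in the degree are due to Roy and Waldschmidt \cite{rw}, Diaz \cite{di}, and Laurent and Roy \cite{lr}. Philippon \cite{ph} formulated the general statement, proved it for $n\leq2$, and treated approximation by cycles in codimension at most $3$. Massold's preprint \cite{ma} gives a statement in any dimension for a fixed ratio $H/\Delta$ and an infinite set of $\Delta$. We do not use it. As far as we know, Theorem~\ref{main} and Corollary~\ref{affine} have been open for general $n$.

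\section{Heights}\label{heights-s}

\subsection{Metrized line bundles}
We need arithmetic intersection theory \cite{bgs} only for the bundles $\Oo(m)$, $m\geq1$, on $\Pp^n_\Zz$, with smooth metrics invariant under conjugation. Such an $A$ has a curvature form $c_1(A)$ and a normalized height function $h_A$. It is {\em semipositive} if $c_1(A)\geq0$, and {\em nef} if also $h_A\geq0$ on $\Pp^n(\Qa)$.

For a variety $Y$ of dimension $p$, the number $A_0\cdots A_p\cdot Y$ is computed on the closure of $Y$ in $\Pp^n_\Zz$. If $D$ is nef then $D^{p+1}\cdot Y\geq0$ \cite[\S5]{z1}.

We write $A-\phi$ for $A$ with its metric multiplied by $e^{\phi}$. Then
\begin{equation}\label{twist}
(A-\phi)\cdot A_1\cdots A_p\cdot Y=A\cdot A_1\cdots A_p\cdot Y-\int_{Y(\Cc)}\phi\,c_1(A_1)\cdots c_1(A_p).
\end{equation}

Let $\omega$ be the Fubini--Study form, and $h(Y)\geq0$ the top self-intersection on $Y$ of $\Oo(1)$ with the Fubini--Study metric. Fix a real $\eta\geq\eta_0$, where $\eta_0\geq3\log(n+1)$ is a sufficiently large constant depending only on $n$. Let $L$ be $\Oo(1)$ with the Fubini--Study metric multiplied by $e^{-\eta}$. Then $h_L=h+\eta$, and we put
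\[ s(Y)=L^{p+1}\cdot Y=h(Y)+(p+1)\eta\,d(Y). \]
For the orbit of a point $\alpha$ this is $d(\alpha)(h(\alpha)+\eta)$.

A form $f$ of degree $j$ has pointwise norm $\|f\|(x)=e^{-\eta j}|f(x)|/\|x\|^j$. Call $f$ {\em small} if it has integer coefficients and $\|f\|\leq1$ on $\Pp^n(\Cc)$.

Let $f$ be small of degree $j$, and not identically zero on a variety $Z$ of dimension $p\geq1$. Let $\sum m_iW_i$ be its divisor on $Z$. Vertical components contribute non-negatively to the inductive formula for intersection numbers, so
\begin{equation}\label{bezout}
\sum m_i\,s(W_i)+\int_{Z(\Cc)}\log\frac1{\|f\|}\,\omega^p\leq j\,s(Z).
\end{equation}
Both terms on the left are non-negative.

\subsection{Chow forms}\label{chow}
Let $F_Y\in\Zz[u_0,\ldots,u_p]$ be the Chow form of $Y$, normalized to be irreducible in this ring. Here each $u_i$ is the tuple of coefficients of a linear form $\ell_i$ on $\Cc^{n+1}$. The polynomial $F_Y$ has degree $d(Y)$ in each $u_i$, and vanishes exactly when the $\ell_i$ have a common zero on $Y(\Cc)$.

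Let $\mathsf m(F_Y)$ be the mean of $\log|F_Y|$ over the product of the unit spheres of the dual norm. We use two standard facts; see \cite[\S\S1.4, 4.3]{bgs} and \cite[\S1]{z2}.
\begin{enumerate}
\item[(a)] The following differ from each other by at most $Cd(Y)$: the height $h(Y)$; the mean $\mathsf m(F_Y)$; the maximum of $\log|F_Y|$ on the same spheres; and the logarithmic Mahler measure of $F_Y$.
\item[(b)] If $\|\cdot\|'$ is another Hermitian norm, with associated $\mathsf m'$ and $\omega'$, then
\[ \mathsf m(F_Y)-\mathsf m'(F_Y)=\sum_{i=0}^p\int_{Y(\Cc)}\log\frac{\|x\|}{\|x\|'}\;\omega'^{\,i}\,\omega^{p-i}. \]
\end{enumerate}

\subsection{Existential closure}
Let $W$ be a variety of dimension $p$, and let $D$ be nef. Intersection with $D^p$ is non-negative on the effective arithmetic divisors of every model of $W$, and vanishes on the principal ones. After normalization it is therefore a globally valued field structure on $\Qq(W)$. Since $\Qa$ is existentially closed \cite{sz}, this functional is a limit of heights along a generic sequence of points. We use the following consequence.

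\begin{thm}[\cite{sz}, \cite{ba}]\label{ec}
Let $A$ be semipositive and $D$ nef. If $A\cdot D^p\cdot W<0$, then the points $\beta\in W(\Qa)$ with $h_A(\beta)<0$ are Zariski dense in $W$.
\end{thm}

To obtain this from \cite{ba}, pass to the normalization of $W$, viewed over its field of constants. It is proved there that a semipositive adelic divisor with big generic part and non-negative essential minimum is pseudo-effective. Such a divisor has non-negative intersection with $D^p$.

\section{Volume via small forms}\label{volume-s}

Let $B_j$ be the set of integer forms of degree $j$ with $\|f\|\leq1/2$ on $\Pp^n(\Cc)$. The difference of two elements of $B_j$ is small. Let $N_j(Y)$ be the logarithm of the number of distinct restrictions to $Y$ of elements of $B_j$. Multiplying by a coordinate that is nonzero on $Y$ shows that $N_j(Y)$ is non-decreasing in $j$.

We start with an upper bound for points. For $\beta\in\Pp^n(\Qa)$, let $\chi_k(\beta)$ be the rank of the group of integer forms of degree $k$ modulo those vanishing at $\beta$.

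\begin{lem}\label{upper}
$N_k(\beta)\leq2k\,\chi_k(\beta)\,h_L(\beta)$.
\end{lem}

\begin{proof}
Let $l$ be the least integer with $\log l>kh_L(\beta)$; so $\log l\leq2kh_L(\beta)$. Suppose $f,f'\in B_k$ differ at $\beta$, and $f-f'$ agrees at $\beta$ with $lg$ for some integer form $g$. Then $0<\|g\|\leq1/l$ at all conjugates of $\beta$. The product formula gives $kh_L(\beta)\geq\log l$, a contradiction. So distinct restrictions remain distinct modulo $l$, and there are at most $l^{\chi_k(\beta)}$ of them.
\end{proof}

The main result of this section is a lower bound. It is an arithmetic counterpart of the bound of Chardin and Philippon for Hilbert functions \cite{cp}.

\begin{thm}\label{count}
Let $k\geq(n+3)^{n+1}$. Every variety $W$ is contained in a variety $Y$ with
\[ k^{\dim Y+1}s(Y)\leq C\,N_k(W). \]
\end{thm}

We will find a determinant divisible by a high power of a Chow form. For a related use of determinants and multiplicities of resultants, see \cite{roy}. The first lemma is the classical B\'ezoutian construction. Write $E_m$ for the polynomials of degree $\leq m$ in $x_1,\ldots,x_n$, over the field under discussion.

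\begin{lem}\label{separator}
Let $\Omega$ be algebraically closed. Let $\xi\in\Omega^n$ be an isolated common zero of $\phi_1,\ldots,\phi_n$, where $\phi_i\in E_{e_i}$ and $e_i\geq1$. Put $b=\sum(e_i-1)$. There is $P\in E_b$ such that:
\begin{enumerate}
\item $P(\xi)=1$, and $P$ vanishes at all other common zeros of the $\phi_i$.
\item If $g\in E_m$, over any extension of $\Omega$, and $g(\xi)\neq0$, then
\[ P\in gE_b+\sum_i\phi_iE_{b+m-e_i}. \]
\end{enumerate}
\end{lem}

\begin{proof}
Write $\phi_i(x)-\phi_i(y)=\sum_lJ_{il}(x,y)(x_l-y_l)$ with $\deg J_{il}<e_i$, and let $J=\det(J_{il})$. Expand $g(x)-g(y)$ in the same way. By Cramer's rule, for any $g\in E_m$,
\begin{equation}\label{cramer}
(g(x)-g(y))\,J=\sum_i(\phi_i(x)-\phi_i(y))\,w_i(x,y),\qquad \deg w_i\leq b+m-e_i.
\end{equation}
Let $\mathcal A$ be the local ring of $\Omega[y]/(\phi_1,\ldots,\phi_n)$ at $\xi$. By Wiebe's lemma \cite[\S2.3]{brh}, $J(\xi,y)$ generates the socle of $\mathcal A$, so it is nonzero there. Choose a linear form $\tau$ on $\mathcal A$ with $\tau(J(\xi,y))=1$. For $\psi\in\mathcal A$ put $P_\psi(x)=\tau(\psi(y)J(x,y))\in E_b$. By \eqref{cramer},
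\[ gP_\psi-P_{g\psi}\in\sum_i\phi_iE_{b+m-e_i}. \]
This persists under extension of scalars.

Let $P=P_1$; then $P(\xi)=1$. Taking $\psi=1/g$ gives (2). If $\xi'$ is another common zero, take $\psi=1$ and a polynomial $g$ that is zero in $\mathcal A$ but has $g(\xi')\neq0$. This gives $P(\xi')=0$.
\end{proof}

\begin{lem}\label{determinant}
Let $Y$, of dimension $p$, be an irreducible component of the zero locus of a set $S$ of forms of degree $j\geq1$ over $\Qq$. Put
\[ t=(n+3)j,\qquad \nu=j\binom{j+p}{p}. \]
Let $V\subset\Qq[X]_t$ be a space of forms vanishing on $Y$, containing $S\cdot\Qq[X]_{t-j}$. Let $e$ be its codimension.
\begin{enumerate}
\item $je\geq\nu\,d(Y)$.
\item There are $g_1,\ldots,g_e$, each a monomial of degree $t$ in $X_0,\ldots,X_n$ and the generic linear forms $\ell_0,\ldots,\ell_p$, whose determinant in $\Qq[X]_t/V$ is a nonzero element of $\Qq[u_0,\ldots,u_p]$ divisible by $F_Y^\nu$.
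\end{enumerate}
\end{lem}

\begin{proof}
Say $X_0$ is nonzero on $Y$. Set $X_0=1$, identifying $\Qq[X]_t$ with $E_t$. Choose $\Qq$-linear combinations $f_1,\ldots,f_{n-p}$ of elements of $S$ such that $Y$ is a component of their zero locus.

Let $\Omega$ be an algebraic closure of $\Qq(u_1,\ldots,u_p)$. The equations $\ell_1=\cdots=\ell_p=0$ cut $Y$ transversally in $d=d(Y)$ smooth points $\xi_1,\ldots,\xi_d\in\Omega^n$. These lie on no other component of the zero locus of the $f_i$. In $\Omega[u_0]$, the polynomial $F_Y$ is a nonzero constant times $\prod_l\ell_0(\xi_l)$. Lemma~\ref{separator}, applied to $f_1,\ldots,f_{n-p},\ell_1,\ldots,\ell_p$ at $\xi_l$, gives a polynomial $P_l$. Here $b\leq nj$, so $b+2j\leq t$.

For $\gamma\in\mathbb N^p$ write $\ell^\gamma=\ell_1^{\gamma_1}\cdots\ell_p^{\gamma_p}$. The polynomials $\ell^\gamma P_l$ with $|\gamma|\leq j$ are linearly independent on $Y$. Indeed, in a nontrivial relation take a term $\ell^\gamma P_l$ with $|\gamma|$ least, and expand at $\xi_l$ in the local coordinates $\ell_1,\ldots,\ell_p$. The coefficient of $\ell^\gamma$ is nonzero. This proves (1).

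For (2), put $\xi=\xi_1$, $P=P_1$ and $Q=(E_t/V)\otimes\Omega$. For $0\leq i\leq j+1$, let $Q^i\subset Q$ be spanned by the vectors
\[ \ell^\gamma x^\kappa,\qquad |\gamma|=i,\quad |\kappa|\leq t-i. \]
For $i\leq j$, let $T^i$ be the $\Omega(u_0)$-span of $Q^{i+1}$ and the vectors
\[ \ell_0^j\ell^\gamma x^\kappa,\qquad |\gamma|=i,\quad |\kappa|\leq t-i-j. \]
Over $\Omega(u_0)$ we have a flag
\[ Q=Q^0\supset T^0\supset Q^1\supset\cdots\supset T^j\supset Q^{j+1}. \]
Choose a basis adapted to this flag, using at each step the displayed spanning vectors. Let $G\neq0$ be its determinant. In an $\Omega$-basis of $Q$ adapted to the $Q^i$, the matrix is block triangular, with entries in $\Omega[u_0]$. So $G$ is a constant times $\prod_{i\leq j}G_i$, where $G_i\in\Omega[u_0]$ is the determinant of the block $Q^i/Q^{i+1}$.

Let $\pi=\ell_0(\xi)$, and let $\mathcal R$ be the localization of $\Omega[u_0]$ at the prime $(\pi)$. Fix $i\leq j$, and let $n_i$ be the number of $\gamma$ with $|\gamma|=i$. For such $\gamma$, take the coefficient of $\ell^\gamma$ in the expansion along $Y$ at $\xi$. These coefficients vanish on $V$ and on $Q^{i+1}$, so they define a map
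\[ \sigma:(Q^i/Q^{i+1})\otimes\mathcal R\to\mathcal R^{n_i}. \]
Let $M_0$ be the submodule spanned by the chosen basis of $T^i/Q^{i+1}$, and let $M$ be its saturation. Each generator of $M_0$ has the form $\ell_0^j\ell^\gamma x^\kappa$, so $\sigma(M_0)\subset\pi^j\mathcal R^{n_i}$.

Now apply Lemma~\ref{separator}(2) with $g=\ell_0^j$, and multiply by $\ell^\gamma$, where $|\gamma|=i$. The terms involving $f_1,\ldots,f_{n-p}$ lie in $V$, and those involving $\ell_1,\ldots,\ell_p$ lie in $Q^{i+1}$. Hence $\ell^\gamma P\in T^i$. As $\ell^\gamma P$ is defined over $\Omega$, its class lies in $M$. The vectors $\sigma(\ell^\gamma P)$ form the standard basis, so $\sigma(M)=\mathcal R^{n_i}$.

Thus $M/M_0$ has length at least $jn_i$, and $\pi^{jn_i}$ divides $G_i$. Since $j\sum_{i\leq j}n_i=\nu$, we find that $\pi^\nu$ divides $G$. Finally $F_Y$ is irreducible over $\Qq$, and $\pi$ is a simple factor of it in $\Omega[u_0]$. A polynomial over $\Qq$ prime to $F_Y$ remains so in $\Omega[u_0]$. Hence $F_Y^\nu$ divides $G$.
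\end{proof}

\begin{prop}\label{isolated}
Let $Y$, of dimension $p$, be an irreducible component of the zero locus of a set $S$ of small forms of degree $j\geq1$. Then
\[ N_{(n+3)j}(Y)\geq c\,j^{p+1}s(Y). \]
\end{prop}

\begin{proof}
Keep $t,\nu$ as above. Let $\Lambda=\Zz[X]_t$, of rank $r\leq(n+1)^t$, with the Euclidean norm $|\cdot|_2$ on coefficients. For any form $f$,
\[ \max_{\|x\|=1}|f(x)|\leq|f|_2\leq(n+1)^{\deg f/2}\max_{\|x\|=1}|f(x)|. \]
Let $I\subset\Lambda$ consist of the forms vanishing on $Y$, and put $R=e^{\eta t/2}$.

Choose independent vectors $v_1,v_2,\ldots\in I$ as follows. Begin with a basis for the span of $S\cdot\Qq[X]_{t-j}$ made of monomial multiples of elements of $S$. These have norm at most $R$. Then, as long as possible, add an element of $I$ whose distance from the real span of the previous vectors lies in $(0,R]$.

Let $V$ be the final span, and $e$ its codimension. Let $\Gamma$ be the orthogonal projection of $\Lambda$ to $V^\perp$. It is a lattice, since $V$ is rational.

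The Gram--Schmidt lengths of the $v_i$ are at most $R$. So each point of $\Gamma$ of norm $\leq R/2$ lifts to some $f\in\Lambda$ with $|f|_2\leq rR$. This $f$ lies in $B_t$, as $\eta_0$ is large. Lifts of distinct points are distinct on $Y$, for otherwise their difference could have been added to the $v_i$. By Blichfeldt's principle, applied to a cube of side $R/(2\sqrt e)$, there are at least $(R/(2\sqrt e))^e/\covol\Gamma$ such points. Hence
\[ N_t(Y)\geq et(\eta/2-C)-\log\covol\Gamma. \]

Compute the determinant $G$ of Lemma~\ref{determinant} in a basis of $\Gamma$. It has integer coefficients, and so does $G/F_Y^\nu$, by Gauss's lemma. When all the variables have modulus $1$ we have $|g_i|_2\leq(n+1)^t$, so Hadamard's inequality gives $|G|\leq(n+1)^{et}/\covol\Gamma$. Take Mahler measures and use \S\ref{chow}(a):
\[ \nu\bigl(h(Y)-Cd(Y)\bigr)\leq et\log(n+1)-\log\covol\Gamma. \]
Combining the two inequalities with $et\geq\nu d(Y)$ gives, for large $\eta_0$,
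\[ N_t(Y)\geq\nu\bigl(h(Y)+\eta\,d(Y)/4\bigr). \]
It remains to note that $\nu\geq j^{p+1}/p!$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{count}]
Let $\Sigma_j$ be the zero locus of all small forms of degree $j$ that vanish on $W$. These sets decrease with $j$. Let $p_j\in\{0,\ldots,n\}$ be the largest dimension of a component of $\Sigma_j$ containing $W$.

Put $j_0=\lfloor k/(n+3)^{n+1}\rfloor$. Among the degrees $(n+3)^ij_0$, $0\leq i\leq n+1$, there are consecutive ones $j$ and $t=(n+3)j$ with $p_j=p_t$. Let $Y\supset W$ be a component of $\Sigma_t$ of this dimension. Then $Y$ is also a component of $\Sigma_j$. Two elements of $B_t$ that agree on $W$ agree on $Y$. So by Proposition~\ref{isolated},
\[ N_k(W)\geq N_t(W)\geq N_t(Y)\geq c\,j^{\dim Y+1}s(Y). \]
Since $j\geq ck$, the theorem follows.
\end{proof}

\section{Proximity}\label{proximity-s}

From now on fix $\theta\in\Pp^n(\Cc)$ and an integer $k\geq(n+3)^{n+1}$. For a variety $Y$ put
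\[ \vol(Y)=k^{\dim Y+1}s(Y). \]
Note that $\vol(Y)\geq k\,d(Y)$.

\subsection{Metrics concentrated at $\theta$}
Write $x\in\Cc^{n+1}$ as $x'+x''$, with $x'$ on the line $\theta$ and $x''$ orthogonal to it. For $a\geq0$ let
\[ \|x\|_a^2=e^{-2a}\|x'\|^2+\|x''\|^2,\qquad \lam_a(x)=\log\frac{\|x\|}{\|x\|_a}. \]
Let $\omega_a$ be the Fubini--Study form of $\|\cdot\|_a$. The function $\lam_a$ is continuous and non-decreasing in $a$, and
\begin{equation}\label{lambda}
0\leq\lam_a\leq a=\lam_a(\theta),\qquad \lam_{a+1}\leq\lam_a+1,\qquad \dist(\theta,x)\leq e^{-\lam_a(x)}.
\end{equation}

Put $\tilde\lam_a(x)=\frac12(\lam_a(x)+\lam_a(\bar x))$. The curvature of $L-\tilde\lam_a$ is the average of two Fubini--Study forms, one of them $\omega_a$. So $L-\tilde\lam_a$ is semipositive, and $D_a=kL-\tilde\lam_a$ satisfies $c_1(D_a)\geq\frac12(\omega+\omega_a)$.

For an algebraic point $\beta$, let $m_a(\beta)$ be the mean of $\lam_a$ over the conjugates of $\beta$. It is also the mean of $\tilde\lam_a$. Call $a$ {\em admissible} if $D_a$ is nef, that is, if
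\[ m_a(\beta)\leq k\,h_L(\beta)\qquad\text{for all }\beta\in\Pp^n(\Qa). \]
The admissible values form a closed interval containing $0$.

In this section and the next, $a$ is admissible, and we write $\lam,\tilde\lam,m,D$ without the index. For $Y$ of dimension $p$, define the {\em average} and the {\em maximal proximity}
\[ q(Y)=\int_{Y(\Cc)}\tilde\lam\,c_1(D)^p,\qquad \rho(Y)=\max_{Y(\Cc)}\lam. \]

\begin{lem}\label{nef}
$L\cdot D^p\cdot Y\leq\vol(Y)/k$, and $q(Y)\leq\vol(Y)$.
\end{lem}

\begin{proof}
By \eqref{twist}, replacing the factors $D$ by $kL$ one at a time does not decrease $L\cdot D^p\cdot Y$. This gives the first inequality. The second follows from $0\leq D^{p+1}\cdot Y=kL\cdot D^p\cdot Y-q(Y)$.
\end{proof}

Given $z\in\Pp^n(\Cc)$, represent it by a unit vector, and let $z^*=\langle\,\cdot\,,z\rangle$. We use the affine chart $\{x:z^*(x)=1\}$, and in it the ball $\Bb_z=\{\|x-z\|<1\}$.

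\begin{lem}\label{equation}
There is a constant $C_1$ such that
\[ q^+(Y):=C_1\bigl(q(Y)+d(Y)\bigr) \]
has the following property. If $q^+(Y)<\lam(z)$, then some complex polynomial $g$ on the chart of $z$ vanishes on $Y(\Cc)$ and satisfies
\[ \sup_{\Bb_z}|g|\leq1,\qquad |g(z)|\geq e^{-q^+(Y)}. \]
\end{lem}

\begin{proof}
Put $d=d(Y)$. Scale $F=F_Y$ so that its maximum modulus on the product of the standard unit balls is $1$. Apply \S\ref{chow}(b) to $\|\cdot\|_a$. The right hand side is at most $\int_{Y(\Cc)}\lam\,(\omega+\omega_a)^p\leq2^{p+1}q(Y)$. With \S\ref{chow}(a), this gives linear forms $u_0,\ldots,u_p$ such that $|u_i(x)|\leq\|x\|_a$ for all $x$, and
\[ |F(u)|\geq\exp\bigl(-2^{n+1}q(Y)-Cd\bigr). \]
In particular $\|u_i\|\leq1$ and $|u_i(z)|\leq e^{-\lam(z)}$.

For $x$ in the chart, each form $u_i-u_i(x)z^*$ vanishes at $x$. So
\[ g_0(x)=F\bigl(u_0-u_0(x)z^*,\ldots,u_p-u_p(x)z^*\bigr) \]
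vanishes on $Y(\Cc)$. On $\Bb_z$ these forms have norm at most $3$, so $|g_0|\leq3^{(p+1)d}$ there.

The function $w\mapsto F\bigl((u_i-we^{\lam(z)}u_i(z)z^*)_i\bigr)$ is bounded by $2^{(p+1)d}$ on the unit disc. Comparing its values at $0$ and $e^{-\lam(z)}$ by the Schwarz lemma, we get
\[ |g_0(z)-F(u)|\leq2^{1+(p+1)d}e^{-\lam(z)}. \]
For large $C_1$ this is at most $|F(u)|/2$, and $g=3^{-(p+1)d}g_0$ has the required properties.
\end{proof}

\begin{cor}\label{bounded}
For every variety $Y$,
\[ \rho(Y)\leq q^+(Y)\leq2C_1\vol(Y). \]
In particular $a\leq C\eta k^{n+1}$.
\end{cor}

\begin{proof}
The conclusion of Lemma~\ref{equation} is impossible for $z\in Y(\Cc)$. This gives the first inequality, and Lemma~\ref{nef} gives the second. For the last statement take $Y=\Pp^n$.
\end{proof}

Next we distribute a small value of a form among the components of its divisor. It will matter that each component may be replaced by any variety containing it.

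\begin{lem}\label{jensen}
Let $Z$ be a variety of dimension $p\geq1$, and $z$ a smooth point of $Z(\Cc)$. Let $f$ be a small form of degree $k$, nonzero on $Z$, with divisor $\sum m_iW_i$. Let $Y_i\supset W_i$ be varieties with $q^+(Y_i)<\lam(z)$. Then
\[ -\log\|f\|(z)\leq\sum m_i\,q^+(Y_i)+C\vol(Z)/k. \]
\end{lem}

\begin{proof}
Let $g_i$ be given by Lemma~\ref{equation} for $Y_i$, and put $g=\prod g_i^{m_i}$. Let $f_0$ be the restriction of $e^{-\eta k}f$ to the chart of $z$. Then $|f_0|\geq\|f\|$, with equality at $z$.

Consider a prime divisor of the normalization of $Z_\Cc$ lying over $W_i$ and meeting the chart. Along it, $f_0$ has order at most $m_i$, and $g$ has order at least $m_i$. So $g/f_0$ is regular on the normalization, over the chart. Thus $\varphi=\log^+|g/f_0|$ is continuous and plurisubharmonic on a resolution. Pushing forward, the current $\varphi\,[Z(\Cc)]$ is positive and has positive $dd^c$.

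For such currents the Lelong--Skoda monotonicity formula holds \cite{sk}. It says that $r^{-2p}\int_{Z(\Cc)\cap\{\|x-z\|<r\}}\varphi$, taken with Euclidean volume, is non-decreasing in $r$. Its limit at $r=0$ is $\varphi(z)$ times the volume of the unit ball of $\Cc^p$. On $\Bb_z$ we have $\varphi\leq\log(1/\|f\|)$, and the Euclidean form is at most $C\omega$. By \eqref{bezout},
\[ \varphi(z)\leq C\int_{Z(\Cc)}\log\frac1{\|f\|}\,\omega^p\leq Ck\,s(Z)\leq C\vol(Z)/k. \]
Now use $|g(z)|\leq e^{\varphi(z)}\|f\|(z)$ and the lower bounds on $|g_i(z)|$.
\end{proof}

\section{Galois orbits}\label{orbits-s}

The conjugates of an algebraic point cannot crowd together too much, by the product formula. This is Fekete's argument, which is combined with existential closure in \cite[\S\S2--3]{byh}. We run it in degree $k$, with an interpolation determinant in the manner of Laurent \cite{la}. Write $\rho(\beta)$ for the maximal proximity of the orbit of $\beta$.

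\begin{prop}\label{orbit}
Let $0<\e\leq1$, and let $\beta\in\Pp^n(\Qa)$ satisfy $m(\beta)\geq\e k\,h_L(\beta)$. Then
\[ \rho(\beta)\geq c\,\e^{n+1}N_k(\beta). \]
\end{prop}

\begin{proof}
Put $\chi=\chi_k(\beta)\leq(n+1)^k$ and $T=k\chi h_L(\beta)$. There are monomials $M_1,\ldots,M_\chi$ of degree $k$, and conjugates $\beta_1,\ldots,\beta_\chi$ of $\beta$, with $\det(M_i(\beta_l))\neq0$.

Let $x_1,\ldots,x_\chi$ be any unit vectors, and let $a_1\geq\cdots\geq a_\chi$ be the numbers $\lam(x_l)$ in decreasing order. We claim that
\begin{equation}\label{vdm}
\log|\det(M_i(x_l))|\leq3k\chi\log(n+1)-\sum_l(l^{1/n}-1)a_l.
\end{equation}
Take unitary coordinates $y_0,\ldots,y_n$ with $\theta=(1:0:\cdots:0)$. The coefficients of $M_i$ in these coordinates have modulus at most $(n+1)^k$. Expand the determinant by columns. We obtain at most $(n+1)^{k\chi}$ terms. Each is a coefficient of modulus at most $(n+1)^{2k\chi}$ times a product $\prod_ly^{\kappa_l}(x_l)$, where the $y^{\kappa_l}$ are distinct monomials of degree $k$.

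Let $t_l$ be the degree of $y^{\kappa_l}$ in $y_1,\ldots,y_n$. By \eqref{lambda}, $|y^{\kappa_l}(x_l)|\leq e^{-t_l\lam(x_l)}$. At most $(t+1)^n$ of the $t_l$ are $\leq t$, so the $l$-th smallest is at least $l^{1/n}-1$. The rearrangement inequality now gives \eqref{vdm}.

Apply \eqref{vdm} to unit vectors representing $\sigma\beta_1,\ldots,\sigma\beta_\chi$, where $\sigma$ ranges over the Galois group of the normal closure of $\Qq(\beta)$. Let $\mathbb E$ denote the mean over $\sigma$. At the finite places the normalized determinant has absolute value at most $1$. So by the product formula, the mean of the left side of \eqref{vdm} is at least $-k\chi h(\beta)$. Since $\eta\geq3\log(n+1)$,
\[ \mathbb E\sum_l(l^{1/n}-1)a_l\leq T. \]
Also $\mathbb E\sum_la_l=\chi\,m(\beta)$. This is at least $\e T$ by hypothesis, and at most $T$ by admissibility. Hence $\mathbb E\sum_ll^{1/n}a_l\leq2T$.

Let $J=\lceil(4/\e)^n\rceil$. Separating the first $J$ terms from the others,
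\[ \e T\leq\mathbb E\sum_la_l\leq J\rho(\beta)+2TJ^{-1/n}\leq J\rho(\beta)+\e T/2. \]
So $\rho(\beta)\geq\e T/(2J)$. Finally $T\geq N_k(\beta)/2$, by Lemma~\ref{upper}.
\end{proof}

The degree of $\beta$ does not appear in Proposition~\ref{orbit}. It can therefore be applied to the points given by existential closure.

\begin{cor}\label{transfer}
Let $0<\e\leq1$ and $k\geq2/\e$. If a variety $W$ satisfies $q(W)\geq\e\vol(W)$, then
\[ \rho(W)\geq c\,\e^{n+1}N_k(W). \]
\end{cor}

\begin{proof}
Choose an integer $k'$ with $\e k/2\leq k'<\e k$. Then $A=k'L-\tilde\lam$ is semipositive. By \eqref{twist} and Lemma~\ref{nef},
\[ A\cdot D^{\dim W}\cdot W\leq\frac{k'}{k}\vol(W)-q(W)<0. \]
By Theorem~\ref{ec}, the points $\beta\in W(\Qa)$ with $m(\beta)>k'h_L(\beta)$ are Zariski dense. There are finitely many small forms of degree $k$. Choose such a $\beta$ off the zeros of all those that are nonzero on $W$. Then $N_k(\beta)=N_k(W)$ and $\rho(W)\geq\rho(\beta)$. Apply Proposition~\ref{orbit} with $\e/2$.
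\end{proof}

\section{Descent to dimension zero}\label{descent-s}

By Corollary~\ref{bounded} there is a largest admissible $a$, and we now fix this value. It is an arithmetic version of a Seshadri constant at $\theta$. Call a variety $Z$ {\em $\e$-close} if $\rho(Z)\geq\e\vol(Z)$.

\begin{lem}\label{start}
Some variety is $c$-close.
\end{lem}

\begin{proof}
Since $a+1$ is not admissible, there is $\beta$ with $m_{a+1}(\beta)>kh_L(\beta)$. By \eqref{lambda}, $m_a(\beta)\geq kh_L(\beta)-1\geq\frac12kh_L(\beta)$. Proposition~\ref{orbit} gives $\rho(\beta)\geq cN_k(\beta)$. By Theorem~\ref{count}, $\beta$ lies on a variety $Z$ with $\vol(Z)\leq CN_k(\beta)$. Since $\rho(Z)\geq\rho(\beta)$, this $Z$ is $c$-close.
\end{proof}

\begin{lem}\label{step}
Let $0<\e\leq1$ and $k\geq C/\e$. An $\e$-close variety $Z$ of dimension $p\geq1$ contains a $c\,\e^{n+2}$-close variety of dimension $p-1$.
\end{lem}

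\begin{proof}
For every variety $Y\supset Z$, Corollary~\ref{bounded} gives
\[ 2C_1\vol(Y)\geq\rho(Y)\geq\rho(Z)\geq\e\vol(Z). \]
So by Theorem~\ref{count}, $N_k(Z)\geq4\delta\vol(Z)$, where $\delta=c\,\e$. We may assume $\delta\leq\e/2$.

Choose a smooth point $z\in Z(\Cc)$ with $\lam(z)>\delta\vol(Z)$. The normalized values at $z$ of the elements of $B_k$ lie in a disc of radius $1/2$. By the box principle there is a small form $f$ of degree $k$, nonzero on $Z$, with
\begin{equation}\label{box}
\|f\|(z)\leq2e^{-N_k(Z)/2}\leq2e^{-2\delta\vol(Z)}.
\end{equation}
Let $\sum m_iW_i$ be its divisor on $Z$. By \eqref{bezout}, $\sum m_i\vol(W_i)\leq\vol(Z)$.

\smallskip
\noindent{\bf Claim.} Some $W=W_i$ satisfies $q^+(Y)\geq\delta\vol(W)$ for every variety $Y\supset W$.
\smallskip

Otherwise choose, for each $i$, a variety $Y_i\supset W_i$ with $q^+(Y_i)<\delta\vol(W_i)$. Then $\sum m_iq^+(Y_i)<\delta\vol(Z)<\lam(z)$. So Lemma~\ref{jensen} applies, and with \eqref{box} it gives
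\[ 2\delta\vol(Z)-\log2\leq\delta\vol(Z)+C\vol(Z)/k. \]
As $\vol(Z)\geq k$, this bounds $k\e$ by a constant depending on $n$. The hypothesis on $k$ excludes this, and the claim follows.

By the claim and Corollary~\ref{bounded}, every $Y\supset W$ has $2C_1\vol(Y)\geq\delta\vol(W)$. So Theorem~\ref{count} gives
\[ N_k(W)\geq c\,\e\vol(W). \]
The claim for $Y=W$, together with $d(W)\leq\vol(W)/k$, gives
\[ q(W)\geq\Bigl(\frac\delta{C_1}-\frac1k\Bigr)\vol(W)\geq c\,\e\vol(W). \]
Corollary~\ref{transfer} now shows that $\rho(W)\geq c\,\e^{n+2}\vol(W)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Start from Lemma~\ref{start}, and apply Lemma~\ref{step} at most $n$ times. The successive values of $\e$ depend only on $n$, so this is possible as soon as $k\geq C$. We arrive at a $c$-close Galois orbit. It contains a point $\alpha$ with
\[ \lam(\alpha)\geq c\,k\,d(\alpha)\bigl(\eta+h(\alpha)\bigr). \]
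On the other hand $\lam(\alpha)\leq a\leq C\eta k^{n+1}$. With \eqref{lambda}, we obtain
\[ d(\alpha)\bigl(\eta+h(\alpha)\bigr)\leq C_2\,\eta k^n,\qquad \log\dist(\theta,\alpha)\leq-c\,k\,d(\alpha)\bigl(\eta+h(\alpha)\bigr). \]
Such a point exists for every $\eta\geq\eta_0$ and every integer $k\geq C$.

Given $H\geq\Delta$ with $\Delta$ large, take $\eta=\eta_0H/\Delta$ and $k=\lfloor\Delta/C_3\rfloor$, where $C_3=(C_2\eta_0)^{1/n}$. Then $d(\alpha)\leq\Delta^n$ and $d(\alpha)h(\alpha)\leq H\Delta^{n-1}$. Moreover $k(\eta+h(\alpha))\geq(H+\Delta h(\alpha))/(2C_3)$, which gives the bound on the distance.
\end{proof}

\begin{rem}
Theorem~\ref{ec} was used only to know that an auxiliary point exists. No bound on its degree enters the estimates. The constants of Theorem~\ref{main} are therefore effectively computable from $n$.
\end{rem}

\begin{question}
Corollary~\ref{affine} bounds the degree of $\gamma$ from above only. In transcendence degree one, the degree can also be bounded from below \cite{lr}. Can one require $d(\gamma)\geq bD_\nu$ in general? The proof above does not give this.
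\end{question}

\end{document}
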